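# Zero-cycles on orthogonal modular varieties

Claude

*Autonomous unpublished manuscript*

## Introduction

The simplest 0-cycles on a projective manifold of dimension $n$ are the products of $n$ divisors. If the manifold is defined over $\overline{\mathbf Q}$ and has $b_1=0$, the conjecture of Beilinson and Bloch predicts that such a product is determined, up to rational equivalence, by its degree. This is a strong constraint, because over $\mathbf C$ the group $CH_0$ is infinite-dimensional as soon as there is a nonzero holomorphic $n$-form, $n\ge2$. The prediction holds for K3 surfaces ([B], [B-V]), where the proof depends on a large supply of rational curves.

We consider modular varieties of orthogonal type. Let $(V,q)$ be a quadratic space over $\mathbf Q$ of signature $(n,2)$. We assume that *$n\ge3$ and $V$ contains a totally isotropic plane*; the second condition is automatic for $n\geq5$. Let $\mathcal D$ be the Hermitian domain of negative planes in $V_{\mathbf R}$, let $\Gamma$ be a neat congruence subgroup of $SO(V)$ acting holomorphically on $\mathcal D$, and let $\overline X$ be a smooth projective toroidal compactification of $X=\Gamma\backslash\mathcal D$. Examples are the moduli spaces of polarized K3 surfaces with level structure, and the Siegel modular threefolds; for the latter we also allow any neat congruence subgroup of $Sp_4(\mathbf Q)$. When $\Gamma$ is small, $\overline X$ is of general type and has many holomorphic $n$-forms.

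**Theorem.** *The intersection product*
$$\operatorname{Pic}(\overline X)^{\otimes n}\longrightarrow CH_0(\overline X)$$
*has infinite cyclic image.*

The main point concerns Kudla's special 0-cycles [K], which are sums of CM points. Bruinier, Rosu and Zemel [BRZ] proved that these cycles, corrected to have degree 0, are the coefficients of a Siegel modular form with values in $CH_0(\overline X)_{\mathbf C}$. They observed that the Beilinson–Bloch conjecture forces this series to vanish for $n$ large, and proposed the problem of proving it. We show that every special 0-cycle is a multiple of the class $c_X$ of a point over a 0-dimensional cusp, in every dimension $n\ge3$ and at every level (Proposition 1). The same then holds for all 0-cycles built from divisors and Chern classes (Proposition 2).

That $c_X$ is independent of the cusp is a theorem of Ma [Ma]. Related cases of the conjecture on products of two curves are due to Gazaki and Love [G-L] and to Qiu [Q]. We use modularity in higher codimension only once, on a product of two modular curves, where the theta correspondence shows that the generating series is zero. An argument with $p$-adic unipotent groups transfers this information to all the Shimura curves in $X$.

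## Proofs

All varieties are complex, and toroidal compactifications are smooth and projective with simple normal crossing boundary. We write $\mathbf A$ for the ring of *finite* adeles of $\mathbf Q$, and $\mathcal S(\cdot)$ for locally constant functions with compact support.

Let $x\in V^r$ have positive definite Gram matrix $q(x)$. The planes orthogonal to $x$ form a subdomain $\mathcal D_x$ of codimension $r$; let $Z(x)$ be the direct image of $\Gamma_x\backslash\mathcal D_x$ in $X$. The *special cycles* are
$$Z(T,\varphi)=\sum_{x\in\Gamma\backslash V^r,\ q(x)=T}\varphi(x)\,Z(x),$$
where $T$ is positive definite and $\varphi\in\mathcal S(V_{\mathbf A}^r)$ is $\Gamma$-invariant.

The Theorem is a consequence of part c) of the following result.

**Proposition 1.** a) *The points of $\overline X$ lying over the 0-dimensional Baily–Borel cusps all have the same class $c_X\in CH_0(\overline X)$.*

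b) *Every special 0-cycle $Z$ has class $\deg(Z)\,c_X$.*

c) *For all divisors $D_1,\dots,D_n$ on $\overline X$ we have $D_1\cdots D_n=\deg(D_1\cdots D_n)\,c_X$.*

Since $\Gamma$ has property (T), we have $H^1(\overline X,\mathbf Q)=0$, so $CH_0(\overline X)$ has no torsion [R]. We therefore take rational coefficients from now on.

We use the following properties of toroidal compactifications ([AMRT], [Ha]; see also [Ma], §4).

- The fibre over a 0-dimensional cusp is a connected union of complete toric varieties, so its points are rationally equivalent.
- Exactly one boundary divisor lies over a given 1-dimensional cusp. Over the open boundary curve it is a torsor under an abelian scheme, and meets no other boundary divisor.
- The maps defined by a change of level, a rational isometry or the inclusion of a subspace extend to suitable toroidal compactifications of the source. They send 0-dimensional cusps to 0-dimensional cusps.

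In particular we may prove a) and b) after shrinking $\Gamma$. Put $G=\operatorname{Spin}(V)$. Until the last paragraph of the proof we assume that $\Gamma=G(\mathbf Q)\cap K$ is neat, with $K\subset G(\mathbf A)$ compact and open. For a subspace $U\subset V$ of signature $(j,2)$, $j\ge1$, put
$$G_U=\operatorname{Spin}(U),\qquad \Gamma_U=G_U(\mathbf Q)\cap K,\qquad X_U=\Gamma_U\backslash\mathcal D_U ,$$
and let $\iota:X_U\to X$ be the natural map. All the groups $G_U$ satisfy strong approximation.

Let $W\subset V$ be a rational negative plane. The group $S_W=\operatorname{Spin}(W)$ is the norm one torus of an imaginary quadratic field $E_W$. Any $g\in G(\mathbf A)$ can be written $g=\kappa\gamma$ with $\kappa\in K$ and $\gamma\in G(\mathbf Q)$, and the image $[gW]$ of $\gamma W$ in $X$ depends only on $g$. Define a 0-cycle of degree 1 by
$$z_W(g)=\int_{S_W(\mathbf A)/S_W(\mathbf Q)}[gsW]\,ds ,$$
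where $ds$ has total mass 1; this is an average over a finite group. The function $z_W$ is left $K$-invariant, and
$$z_W(\kappa\gamma h)=z_{\gamma W}(\gamma h\gamma^{-1}).\tag{1}$$
If $W\subset U$ and $h\in G_U(\mathbf A)$, then $z_W(h)$ is the image of the cycle defined in the same way on $X_U$, or on any cover of $X_U$ of smaller level.

**Lemma 1.** a) *On $X_U$, at any neat level, the special 0-cycles and the cycles $z_W(g)$ span the same space.*

b) *For $y\in V$ with $q(y)>0$, the divisor $Z(y)$ of $X$ is of the form $Z(q(y),\varphi)$.*

*Proof.* Write $K$ for the level in $G_U(\mathbf A)$. Let $x\in U^j$ have positive definite Gram matrix in case a); let $U=V$ and $x=y$ in case b). The stabilizer $G_x=\operatorname{Spin}(x^\perp)$ is connected, so by Lang's theorem $Kx$ is open in the set of adelic vectors with Gram matrix $q(x)$. Hence the special cycles are spanned by the sums
$$\sum_{x'\in\Gamma_U\backslash O}Z(x'),\qquad O=\{\text{rational points of }Kx\},$$
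and each of these sums is a special cycle.

Let $x'\in O$. By Witt's theorem $x'=\sigma x$ with $\sigma\in SO(U)(\mathbf Q)$. At each prime, the spinor norm of $\sigma$ is a spinor norm of $SO(x^\perp)$. It is also a global one. In case b) this holds because $x^\perp$ is isotropic. In case a), put $W=x^\perp$: a rational number which is a norm from $E_W$ at all finite places is a norm, by the product formula and Hasse's theorem. So $\sigma$ can be chosen in the image of $G_U(\mathbf Q)$, and
$$O=\bigl(G_U(\mathbf Q)\cap K\,G_x(\mathbf A)\bigr)\,x .$$

In case b), strong approximation for $G_x$ gives $O=\Gamma y$. In case a) we get
$$\Gamma_U\backslash O=(K\cap S_W(\mathbf A))\backslash S_W(\mathbf A)/S_W(\mathbf Q),$$
so the sum above is a positive multiple of $z_W(1)$. We conclude by (1). ∎

The next lemma deals with $U=(M_2(\mathbf Q),\det)$. Here $G_U=SL_2\times SL_2$, and the variety of level $N\geq3$ is the square of the open modular curve $Y(N)$. The obstruction in its proof is incoherence in Kudla's sense: no quaternion algebra is ramified only at infinity.

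**Lemma 2.** *The special 0-cycles vanish in $CH_0(Y(N)\times Y(N))_{\mathbf Q}$.*

*Proof.* Let $H=\operatorname{GSpin}(U)$ be the group of pairs in $GL_2\times GL_2$ with equal determinants. Let $M$ be its Shimura variety for the principal level $K_N$. It is a union of components of $Y_N\times Y_N$, where $Y_N$ is the disconnected modular curve of level $N$. Kudla [K] defines classes $Z(T,\varphi)\in CH_0(M)_{\mathbf C}$ for $T\ge0$ and $\varphi\in\mathcal S:=\mathcal S(U_{\mathbf A}^2)^{K_N}$, compatibly with the Hecke operators of $H$. For $T>0$ they restrict to our special cycles on the neutral component. As we are free to increase $N$, it suffices to show that these classes are all zero.

By Kudla's modularity conjecture, proved in [YZZ] and [B-R], the series
$$\Theta(\varphi)=\sum_{T\ge 0} Z(T,\varphi)\,e^{2\pi i\operatorname{tr}(T\tau)}$$
is a Siegel modular form of genus 2 and weight 2, and $\Theta$ is equivariant for the Weil representation of $Sp_4(\mathbf A)$ on $\mathcal S$. For singular $T$ the class $Z(T,\varphi)$ is by definition divisible by the class of the tautological line bundle. That class is torsion on $M$, since $\Delta(\tau_1)\Delta(\tau_2)$ does not vanish. This applies to every $\varphi$, so all the $\Theta(\varphi)$ are cusp forms.

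The space $CH_0(Y_N\times Y_N)_{\mathbf C}$ is a quotient of $J(\mathbf C)\otimes J(\mathbf C)\otimes\mathbf C$, where $J$ is the Jacobian of the completion of $Y_N$. The Hecke operators of $H$ prime to $N$ are induced by products of the usual Hecke correspondences. Thus $CH_0(M)_{\mathbf C}$ is a sum of eigenspaces for them, indexed by pairs $(\sigma_1,\sigma_2)$ of unitary cuspidal representations of $GL_2$ of weight 2.

Suppose $\Theta\ne0$. Project to an eigenspace, apply a linear form, and project to an irreducible summand of the space of cusp forms. We obtain a cuspidal representation $\pi=\pi_\infty\otimes\pi_f$ of $Sp_4$ and a nonzero equivariant map $\mathcal S\to\pi_f$, which transforms under the Hecke operators of $H$ according to some $(\sigma_1,\sigma_2)$. The module $\pi_\infty$ has lowest weight $(2,2)$, and each $\pi_p$ occurs in the theta correspondence with the split space $U_p$.

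By the unramified theta correspondence [Ra], the partial standard $L$-function of $\pi$ is
$$L^S(s,\pi)=\zeta^S(s)\,L^S(s,\sigma_1\times\sigma_2).$$
The second factor has no zero at $s=1$ [S], so $L^S(s,\pi)$ has a pole there. By a theorem of Kudla and Rallis ([K-R], §7.2; see also [KRS]), such a pole implies that $\pi$ has a nonzero theta lift to $O(U')$, for some 4-dimensional quadratic space $U'$ of trivial discriminant. Thus $U'$ is similar to the norm form of a quaternion algebra $B$. After changing the sign of the form if necessary, every $\pi_v$ occurs in the local correspondence with $U'_v$.

For an irreducible representation of $Sp_4(\mathbf Q_p)$, the dimensions of first occurrence in the two even Witt towers of trivial discriminant have sum 12 [S-Z]. Since $4+4<12$, the space $U'_p$ is split. So $B$ splits at every prime, hence at infinity, and $U'$ has signature $(2,2)$.

It remains to see that $\pi_\infty$ does not occur in the correspondence with $O(2,2)$. Its $U(2)$-types have highest weights $(a,b)$ with $a\ge b\ge2$, and the one of minimal degree in the Fock model is $(2,2)$. If $\pi_\infty$ occurred, this type would appear in the joint harmonics [Ho]. The partition $(2,2)$ would then label a representation of $O(2)$, so its first two columns would have total length at most 2 [K-V]. This contradiction shows that $\Theta=0$. ∎

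The last lemma is an eigenvalue argument, of the kind used for abelian surfaces in [B].

**Lemma 3.** *Let $\overline X_U$ be a toroidal compactification of $X_U$, of dimension $j$. Any product of $j$ boundary divisors is represented by a cycle lying over the 0-dimensional cusps.*

*Proof.* A product is supported on the intersection of its factors. So we only have to treat $D^j$, where $D$ lies over the 1-dimensional cusp given by an isotropic plane $I\subset U$. Let $D^\circ$ be the part of $D$ over the open boundary curve; it is a torsor under an abelian scheme of relative dimension $j-2$. Let $\mathcal N$ be its normal bundle. We must show that $\alpha=c_1(\mathcal N)^{j-1}$ is zero in $CH_0(D^\circ)$.

Write $U=I\oplus U_0\oplus I'$, with $I'$ isotropic and dual to $I$, and $U_0=(I\oplus I')^\perp$. For an integer $k>1$, let $h$ be the isometry acting on the three summands by $k,1,k^{-1}$. By neatness, the stabilizer $\Gamma_I$ of $I$ in $\Gamma_U$ is the intersection of $K$ with the rational points of $SL(I)\ltimes R$, where $R$ is the unipotent radical of the parabolic subgroup of $I$.

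Conjugation by $h$ is an endomorphism of $SL(I)\ltimes R$ depending polynomially on $k$. It preserves the integral points outside a fixed finite set of primes. At these primes it is close to the identity if $k\equiv1$ modulo a sufficiently divisible integer. We choose $k$ in this way, so that $h\Gamma_Ih^{-1}\subset\Gamma_I$.

The stabilizer of $I$ in $\Gamma'=\Gamma_U\cap h^{-1}\Gamma_Uh$ is then $\Gamma_I$ again. The elements $1$ and $h$ define two morphisms from a toroidal compactification of $\Gamma'\backslash\mathcal D_U$ to $\overline X_U$. The first identifies the open boundary divisor of $I$ with $D^\circ$, and is étale along it. In Siegel domain coordinates the second is $(\tau,z,w)\mapsto(\tau,kz,k^2w)$, and an exponential of $w$ is a local equation of $D^\circ$. We get an algebraic endomorphism $u$ of $D^\circ$ over the boundary curve, with linear part $k$, such that $u^*\mathcal N\cong\mathcal N^{\otimes k^2}$.

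The fixed locus of $u$ is a finite étale cover of the boundary curve. After this base change, $D^\circ$ is an abelian scheme and $u$ is multiplication by $k$. Now $u^*\alpha=k^{2j-2}\alpha$, whereas the eigenvalues of $u^*$ on the rational Chow groups are among the $k^i$ with $0\le i\le 2j-4$ [D-M]. Hence $\alpha=0$. ∎

*Proof of Proposition 1.* Fix a rational negative plane $W$, and let $f(g)\in CH_0(\overline X)$ be the class of $z_W(g)$.

*Step 1: additivity.* The sum of two hyperbolic planes is isometric to $W\oplus(-W)$. By our assumption on $V$ and Witt cancellation, $W^\perp$ therefore contains a plane $P\cong-W$. For any such $P$, the space $U=W\oplus P$ is isometric to $(M_2(\mathbf Q),\det)$, so $G_U=G_1\times G_2$ with $G_i\cong SL_2$. We claim that
$$f(gh_1h_2)-f(gh_1)-f(gh_2)+f(g)=0\qquad\text{for } g\in G(\mathbf A),\ h_i\in G_i(\mathbf A).\tag{2}$$

By (1) we may assume $g=1$. For suitable $N$ we have a map $Y(N)^2\to X$, which induces a homomorphism $CH_0(X(N)^2)\to CH_0(\overline X)$. Let $o$ be a cusp of $X(N)$. The endomorphism
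$$(a,b)\longmapsto(a,b)-(a,o)-(o,b)+(o,o)$$
of $CH_0(X(N)^2)$ kills the points of the boundary, because differences of cusps are torsion [Dr]. It thus factors through $CH_0(Y(N)^2)$, and kills $z_W(h_1h_2)$ by Lemmas 1 and 2. In $CH_0(X(N)^2)$ we obtain
$$z_W(h_1h_2)=z_1\times o+o\times z_2-(o,o),$$
where $z_i$ is the $i$-th projection of $z_W(h_1h_2)$. Since $z_i$ depends only on $h_i$, this gives (2).

*Step 2: invariance under unipotent elements.* Let $p$ be a prime split in $E_W$, and let $e$ be a nonzero isotropic vector of the hyperbolic plane $W_p$. The map $v\mapsto1+ev$, computed in the Clifford algebra, is a homomorphism $W_p^\perp\to G(\mathbf Q_p)$. Fix $g\in G(\mathbf A)$. We claim that the locally constant function
$$F(v)=f\bigl(g(1+ev)\bigr),\qquad v\in W_p^\perp,$$
is constant.

Let $u,u'$ be an isotropic basis of $P_p$. The elements $1+eu$ and $1+eu'$ lie in root groups of $G_U$ for two orthogonal roots, hence in different factors of $G_U$. So (2) gives
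$$F(v+u+u')-F(v+u)-F(v+u')+F(v)=0.\tag{3}$$
We may replace $P$ by its image under any element of $SO(W^\perp)(\mathbf Q)$, and this group is dense in $SO(W^\perp)(\mathbf Q_p)$. By continuity and Witt's theorem, (3) holds for *all* isotropic vectors $u,u'\in W^\perp_p$ that are not orthogonal.

Fix an isotropic $u\neq0$. Since $\dim W^\perp=n\ge3$, the isotropic vectors not orthogonal to $u$ span $W_p^\perp$. By (3), the difference $F(v+u)-F(v)$ is therefore a constant $\delta$. For $m$ large we have
$$F(v)=F(v+p^mu)=F(v)+p^m\delta,$$
so $\delta=0$. The isotropic vectors span $W_p^\perp$, and the claim follows.

*Step 3: Shimura curves.* Let $U=W\oplus\mathbf Qy$ with $0\neq y\in W^\perp$, and let $C$ be the smooth completion of the curve $X_U$. Let $\xi_U\in CH_0(C)$ be the multiple of degree 1 of the class $K_C+(\text{cusps})$. We claim that
$$f(1)=\iota_*\xi_U.\tag{4}$$

Choose $p$ split in $E_W$ such that $K_U=K\cap G_U(\mathbf A)$ has the direct factor $SL_2(\mathbf Z_p)$ in $G_U(\mathbf Q_p)\cong SL_2(\mathbf Q_p)$. This last group is generated by the elements $1+ey$ with $e\in W_p$ isotropic. By Step 2, $f$ is right invariant under it. As it is normal in $G_U(\mathbf A)$, the restriction of $f$ to $G_U(\mathbf A)$ is also left invariant under it.

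Let $t$ be the Hecke correspondence on $C$ given by
$$K_U\operatorname{diag}(p,p^{-1})K_U=\coprod_{i=1}^dK_Ua_i,\qquad a_i\in G_U(\mathbf Q_p).$$
On $C$ we have $t\,z_W(h)=\sum_i z_W(a_ih)$, and therefore $\iota_*t^mz_W(1)=d^mf(1)$ for all $m\ge 0$. We also have $t\,\xi_U=d\,\xi_U$, because $t$ is étale over $X_U$.

Let $\chi$ be the characteristic polynomial of $t$ on $H^1(C,\mathbf Q)$. Then $\chi(d)\ne0$: a cusp form of weight 2 with eigenvalue $d$ would be fixed by $G_U(\mathbf Q_p)$, hence zero by strong approximation. Since $\chi(t)$ kills the Jacobian of $C$,
$$0=\iota_*\chi(t)\bigl(z_W(1)-\xi_U\bigr)=\chi(d)\bigl(f(1)-\iota_*\xi_U\bigr),$$
which proves (4).

*Step 4: proof of* a) *and* b). We connect the Shimura curves by chains, as is done for rational curves in [B] and [B-V]. If two rational negative planes meet in a line, their sum $U$ has signature $(1,2)$. By (4), the two cycles $z_W(1)$ then have the same class.

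Let $W,W'$ be arbitrary rational negative planes. Choose nonzero vectors $w\in W$ and $w'\in W'\cap w^\perp$. They span a negative plane which has nonzero intersection with both $W$ and $W'$. Hence the class of $z_W(1)$ is independent of $W$. Call it $c_X$. By Lemma 1, every special 0-cycle is a multiple of $c_X$.

An isotropic line of $V$ lies in some $U$ of signature $(1,2)$. Then $C$ is a modular curve, so $\xi_U$ is a combination of cusps, and equals the class of each cusp by [Dr]. By (4), the fibre of $\overline X$ over the given 0-dimensional cusp contains a point of class $c_X$. So all its points have this class.

*Step 5: proof of* c). Let $\overline X_U$ be a toroidal compactification of dimension $j$ mapping to $\overline X$. Let $\mathcal P_U\subset\operatorname{Pic}(\overline X_U)_{\mathbf Q}$ be spanned by the boundary divisors and the closures of the special divisors $Z(m,\varphi)$, $m>0$, of $X_U$.

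The tautological class $\lambda$ of $X_U$ is a combination of the $Z(m,\varphi)$. Otherwise Borcherds' modularity theorem ([Bo], [YZZ]) would produce a nonzero constant modular form of positive weight. If $U'=y^\perp\subset U$ with $q(y)>0$, the pull-back of $Z(m,\varphi)$ to $X_{U'}$ is a combination of special divisors and $\lambda$ ([YZZ], §3). So $\mathcal P_U$ pulls back into $\mathcal P_{U'}$.

We prove by induction on $j$ that
$$\iota_*(D_1\cdots D_j)\in\mathbf Q\,c_X\qquad\text{for } D_1,\dots,D_j\in\mathcal P_U .$$
We may assume that each $D_i$ is one of the generators. If all are boundary divisors, apply Lemma 3 and a). Otherwise we may assume that $D_1$ is special. If $j=1$, apply Lemma 1 a) and Step 4. If $j>1$, then $D_1$ is a combination of direct images of varieties $\overline X_{U'}$ with $U'=y^\perp$, and we conclude by the projection formula and the induction hypothesis.

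Now return to the original group $\Gamma$. For $n\ge3$ the rational $(1,1)$-classes on $X$ are spanned by the divisors $Z(y)$ ([BLMM]; [H-H] for Siegel threefolds). As $H^1(\overline X,\mathbf Q)=0$, the closures of these divisors and the boundary divisors span $\operatorname{Pic}(\overline X)_{\mathbf Q}$. By Lemma 1 b), their pull-backs to the cover of level $K$ belong to $\mathcal P_V$. The case $j=n$ above gives c). ∎

**Remarks.** 1) By Shimura's reciprocity law, $z_W(1)$ is the average of the conjugates of the point $[W]$ over $\mathbf Q^{\rm ab}$. So Proposition 1 proves the Beilinson–Bloch prediction for all 0-cycles defined over $\mathbf Q^{\rm ab}$ and supported on such points. On a Siegel threefold these points are the abelian surfaces isogenous to the square of a CM elliptic curve. On a moduli space of K3 surfaces they are the surfaces of Picard number 20.

2) The result of [BLMM], which depends on Arthur's classification, is used only in the last paragraph of the proof. Parts a) and b) do not need it, nor does c) for special and boundary divisors.

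The Chern classes give further natural 0-cycles on $\overline X$. They are proportional to $c_X$ as well.

**Proposition 2.** *Every polynomial of weighted degree $n$ in divisors and Chern classes of $\overline X$ is a multiple of $c_X$. In particular $c_n(\overline X)=e(\overline X)\,c_X$, where $e$ is the topological Euler number.*

*Proof.* By Proposition 1 it suffices to express the Chern classes as rational polynomials in divisors. By the residue sequence we may replace $\Omega^1$ by the logarithmic cotangent bundle. This bundle is $L\otimes(L^\perp/L)$, where $L\subset\mathcal V$ are the canonical extensions of the tautological line bundle and of the flat bundle attached to $V$ [M]. Its Chern character is
$$e^{\lambda}\bigl(\operatorname{ch}\mathcal V-e^\lambda-e^{-\lambda}\bigr),\qquad \lambda=c_1(L).$$
We show that $\operatorname{ch}\mathcal V=n+2$. For this we may assume $\Gamma\subset G(\mathbf Q)$.

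The Clifford algebra of $V$, with $G$ acting by left multiplication, defines the Kuga–Satake variation of Hodge structure. It is polarized of weight one, with unipotent local monodromies. By the theorem of Esnault and Viehweg [E-V], the Chern character of its canonical extension is concentrated in degree 0. The tensor square of this representation of $G$ is a multiple of $\bigwedge^\bullet V$, so $\operatorname{ch}\bigwedge^\bullet\mathcal V=2^{n+2}$. In terms of the Chern roots $x_i$ of $\mathcal V$,
$$\sum_i\log\frac{1+e^{x_i}}2=0 .$$
As in [E-V], §2, the Taylor coefficients of $\log\frac{1+e^x}{2}$ in positive even degrees are nonzero. Hence the even power sums of the $x_i$ vanish. The odd ones vanish because $\mathcal V$ is self-dual. ∎

The Beilinson–Bloch conjecture predicts that each single point $[W]$ has class $c_X$, but our argument reaches only the averages $z_W(g)$. It also leaves open the case of Hilbert modular surfaces, and that of spaces of Witt index one with $n=3$ or $4$. These varieties contain no product of two modular curves to which Lemma 2 could be applied.
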